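\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\dist}{\mathrm{dist}}
\allowdisplaybreaks

\begin{document}

\title[LDP for occupation times in the plane]{Matching Large Deviation Bounds for Occupation Times of Lattice Gases in the Plane}
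\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study long time averages of reversible Kawasaki dynamics on $\Z^2$. For non-gradient rates and interacting Gibbs measures, including the Ising lattice gas at every temperature, we prove a full large deviation principle for the occupation measure. Its speed is $t/\log t$, and its rate function is explicit in terms of the conductivity. We also find the exact constant in the decay of the probability that a site stays empty. The probabilistic part of the proof averages the Dirichlet form locally on every annulus, and gives upper and lower bounds for all finite range interactions. The analytic part matches these bounds, by characterising closed forms without a spectral gap for the Kawasaki dynamics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction \& Main Result}

This paper concerns long time averages of a lattice gas on $\Z^2$. A configuration is an element $\eta$ of $X:=\{0,1\}^{\Z^2}$. The occupation numbers at the ends of a nearest-neighbour edge $b$ are exchanged at rate $c_b(\eta)$, which produces the configuration $\eta^b$. On local functions, the generator is
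\begin{equation}\label{eq:gen}
\mathcal{L}F=\sum_b c_b\nabla_bF,\qquad \nabla_bF(\eta):=F(\eta^b)-F(\eta).
\end{equation}
The rates are local, strictly positive and translation covariant. They satisfy the detailed balance condition $c_b(\eta^b)=c_b(\eta)e^{\nabla_bH(\eta)}$ for a translation invariant Hamiltonian $H=\sum_{|A|\ge2}J_A\prod_{x\in A}\eta_x$ of finite range $R$. No gradient condition is imposed. We start the process from a Gibbs measure $\mu$ with chemical potential $\lambda_0\in\R$, write $\PP$ for its law, and study the occupation measure
\[
\Pi_t:=\frac1t\int_0^t\delta_{\eta(t')}\,dt'\in\mathcal{P}(X).
\]
It encodes all additive functionals, and in particular the occupation time of the origin.

\medskip\noindent
Because of the conservation law, the large deviations of such averages depend on the dimension. The speed is $\sqrt t$, $t/\log t$ and $t$ in dimensions $1$, $2$ and $d\ge3$ respectively. This was shown for independent walks by Cox and Griffeath \cite{CG84}, and for symmetric simple exclusion by Landim \cite{La92}. The plane is the critical case, and there the rate function for simple exclusion was only identified later, by Chang, Landim and Lee \cite{CLL04}. Recently, Seo and Tsunoda \cite{ST26} treated the zero-range process in dimension one, and Gu, Yang and Zhao \cite{GYZ26} obtained scaling limits of additive functionals for non-gradient exclusion in the critical cases. To our knowledge, the planar large deviation problem has remained open for every model with a nonlinear hydrodynamic equation. The same is true of the probability that a site stays empty, whose order for simple exclusion goes back to Arratia \cite{Ar85}, and which was studied heuristically for general diffusive gases in \cite{MVK14}. We solve both problems in Theorems \ref{thm:main} and \ref{thm:empty}. There are two obstacles.

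\medskip\noindent
The first is to connect the state at one point with spatial averages. Fehrman, Gess and Heydecker \cite[Section 3]{FGH25} observed that a Dirichlet form controls only what the macroscopic entropy dissipation controls. Since $H^1(\R^2)$ does not embed in $C(\R^2)$, the pointwise two-block estimate is false. They restore an averaged estimate in infinite volume by averaging over translations on the scale of a test function, after which no edge carries an atypical share of the Dirichlet form. This idea is our starting point. Here the failure of the embedding is the mechanism of the deviation itself: as in \cite{CLL04}, the profile changes gradually over all scales between $1$ and $\sqrt t$. We therefore average on each annulus separately (Lemma \ref{lem:repl}), and join the annuli by a sharp differential inequality in the logarithm of the radius (Proposition \ref{prop:energy}). The density is not a suitable variable for this, since it jumps at a phase transition. We use instead an observable which measures the chemical potential, and whose gradient is exactly a divergence in configuration space (Lemma \ref{lem:h}).

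\medskip\noindent
The second obstacle is that the resulting bounds, stated in Theorem \ref{thm:partial}, involve two different conductivities. One is defined by a Thomson principle over flows, and the other by a Dirichlet principle over correctors. Their equality amounts to Varadhan's characterisation of closed forms \cite{Va93}. We refer to \cite{KL99,BS21} for product measures, and to \cite{FGW24} for a quantitative alternative in that setting. For Gibbs measures it was proved by Varadhan and Yau \cite{VY97}, using a spectral gap for the Kawasaki dynamics and mixing conditions which exclude phase transitions. In Theorem \ref{thm:closed} we prove it at a single chemical potential, assuming only that the Glauber dynamics is exponentially ergodic there. Since the rate function is an integral over chemical potentials, a null set of exceptional values does no harm.

\medskip\noindent
\emph{Hypotheses on the lattice gas.} Let $E_x(\eta)$ be the change in $H$ when $\eta_x$ is changed from $0$ to $1$, and put $u(\lambda):=e^\lambda/(1+e^\lambda)$. The set $\cG(\lambda)$ of Gibbs measures consists of those laws under which, given all other spins, $\eta_x=1$ with probability $u(\lambda-E_x)$. We let $\cG(\mp\infty)$ consist of the point mass at the empty, respectively full, configuration. In the heat-bath dynamics each site has a rate one Poisson clock. When it rings, $\eta_x$ is set to $1$ if a fresh uniform variable is below $u(\lambda-E_x)$, and to $0$ otherwise.

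We call $\lambda$ \emph{regular} if, for some $C,m_0>0$, any two copies of this dynamics driven by the same clocks and uniform variables disagree at a given site at time $t$ with probability at most $Ce^{-m_0t}$. Gibbs measures are stationary for the dynamics, so in this case $\cG(\lambda)$ has a single element $\mu_\lambda$. Our hypotheses are the following.
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item The Hamiltonian and the rates are invariant under rotation by a right angle.
\item Lebesgue-almost every $\lambda$ is regular.
\item Every Gibbs measure lies in the closed convex hull of $\{\mu_\lambda:\lambda\text{ regular}\}$.
\end{enumerate}
Write $\tau_x$ for translations, $\Gamma_F:=\sum_x\tau_xF$ and $c_j:=c_{0,e_j}$. At regular $\lambda$, the conductivity is given by the usual formula
\begin{equation}\label{eq:sigma}
\sigma(\lambda)|p|^2=\frac12\inf_{F\text{ local}}\ \sum_{j=1}^2\mu_\lambda\Big(c_j\big[p_j(\eta_0-\eta_{e_j})+\nabla_{0,e_j}\Gamma_F\big]^2\Big),\qquad p\in\R^2.
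\end{equation}
It is a scalar by (A1), and taking $F=0$ gives $\sigma\le Cu(1-u)$.

\begin{definition}[Rate Function]
Let $\cC$ be the set of mixtures $m=\int\nu_\lambda\,w_m(d\lambda)$, where $\nu_\lambda\in\cG(\lambda)$ and $w_m$ is a probability measure on $[-\infty,\infty]$. Set
\begin{equation}\label{eq:rate}
\Psi(\lambda):=\int_{\lambda_0}^{\lambda}\sqrt{\sigma(\lambda')}\,d\lambda',\qquad \cI(m):=\pi\int\Psi(\lambda)^2\,w_m(d\lambda)\quad\text{for }m\in\cC,
\end{equation}
and $\cI(m):=\infty$ otherwise.
\end{definition}

We will see in Section \ref{sec:prelim} that $\cC$ is compact and that $w_m$ depends continuously on $m$. Hence $\cI$ is a good rate function for the weak topology on $\mathcal{P}(X)$.

\begin{theorem}\label{thm:main}
Assume (A1-3), and let $\mu\in\cG(\lambda_0)$. For every open $\mathcal{U}\subset\mathcal{P}(X)$ and every closed $\mathcal{A}\subset\mathcal{P}(X)$,
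\[
\liminf_{t\to\infty}\frac{\log t}{t}\log\PP(\Pi_t\in\mathcal{U})\ge-\inf_{\mathcal{U}}\cI,\qquad
\limsup_{t\to\infty}\frac{\log t}{t}\log\PP(\Pi_t\in\mathcal{A})\le-\inf_{\mathcal{A}}\cI.
\]
\end{theorem}

\begin{theorem}\label{thm:empty}
Assume (A1-2), and let $\mu\in\cG(\lambda_0)$. For finite nonempty $A\subset\Z^2$, let $T_A$ be the first time at which $A$ contains a particle. Then
\[
\lim_{t\to\infty}\frac{\log t}{t}\log\PP(T_A>t)=-\pi\Big(\int_{-\infty}^{\lambda_0}\sqrt{\sigma(\lambda)}\,d\lambda\Big)^2.
\]
\end{theorem}

\begin{remark}\rm
Hypotheses (A2-3) do not involve the rates. They hold for $H=0$ and, by Dobrushin's contraction argument, for all sufficiently weak interactions. They also hold for the Ising lattice gas $H=-\beta\sum_{\{x,y\}:|x-y|=1}\eta_x\eta_y$ at every $\beta>0$, by the following known results.
\begin{itemize}
\item For $\lambda\ne-2\beta$, the influence of the boundary condition on the centre of a square decays exponentially in its side \cite{SS95,Ott20}.
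\item For attractive systems, this implies uniform exponential convergence of the infinite volume Glauber dynamics \cite[Theorem 3.1]{MO94}. By monotonicity, $\lambda$ is then regular.
\item At $\lambda=-2\beta$, every Gibbs measure is a mixture of the two one-sided limits of $\mu_\lambda$ \cite{Ai80,Hi81}.
\end{itemize}
\end{remark}

\begin{remark}\rm
By contraction, $t^{-1}\int_0^tV(\eta(t'))dt'$ satisfies a large deviation principle for every continuous $V$. Its rate function is the lower convex envelope of the points $(\nu(V),\pi\Psi(\lambda)^2)$, $\nu\in\cG(\lambda)$. For simple exclusion at density $\rho_0$ and $V=\eta_0$, this is $\pi[\arcsin(2\rho-1)-\arcsin(2\rho_0-1)]^2$, which is the result of \cite{CLL04} in our normalisation of time. For the Ising gas started from a pure phase at coexistence, the rate function of the occupation time vanishes on the whole coexistence interval. We do not determine the smaller speed which governs that interval.
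\end{remark}

The paper has two parts. After the preliminaries of Section \ref{sec:prelim}, Sections \ref{sec:repl}--\ref{sec:lower} prove Theorem \ref{thm:partial}, which needs none of (A1-3). Section \ref{sec:closed} characterises closed forms, and Section \ref{sec:equiv} uses this to match the bounds.

\section{Preliminaries}\label{sec:prelim}

The changes of measure in Section \ref{sec:lower} produce inhomogeneous Hamiltonians. In this section, $H$ may therefore contain one-body terms and need not be translation invariant. We only require that it has range at most $R$, that $|E_x|\le B$, and that the rates are reversible, of bounded range, and bounded above and below. Constants $C,c>0$ depend only on these bounds unless stated otherwise. We write $\eta^x$ for the flip at $x$, $\eta^{xy}$ for the exchange of two arbitrary sites, $\nabla_{xy}$ for the corresponding difference, and $\Lambda_\ell:=[-\ell,\ell]^2\cap\Z^2$.

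\subsection{Preliminaries on Lattice Gases}
For every Gibbs measure $\nu$, the adjoint of $\nabla_b$ in $L^2(\nu)$ is $\nabla_b^*F=e^{-\nabla_bH}F(\eta^b)-F(\eta)$. For a probability density $f$ with respect to $\nu$, we set
\[
\fd_b(f):=\tfrac12\nu\big(c_b(\nabla_b\sqrt f)^2\big),\qquad \fd(f):=\sum_b\fd_b(f).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hell}
\nu(|\nabla_bf|)\le C\fd_b(f)^{1/2}.
\end{equation}
We use two standard facts about translation invariant $H$. First, the set $\{(\lambda,\nu):\nu\in\cG(\lambda)\}$ is compact in $[-\infty,\infty]\times\mathcal{P}(X)$. Second, canonical Gibbs measures are mixtures of Gibbs measures \cite{Ge79}; that is,
\begin{equation}\label{eq:georgii}
m\in\cC\iff m(\nabla_b^*F)=0\ \text{ for all edges $b$ and all local }F.
\end{equation}
In particular, $\cC$ is compact and convex. We write $\Ent$ for relative entropy. The next estimate is a form of the Donsker--Varadhan bound \cite{DV75}.

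\begin{lemma}\label{lem:DV}
Let $\PP$ be the law on $[0,t]$ of the dynamics started from a Gibbs measure $\nu$. Let $\QQ$ have a bounded density with respect to $\PP$, and define $f$ by $f\nu=\E_\QQ[\Pi_t]$. Then $\Ent(f\nu|\nu)\le\Ent(\QQ|\PP)$ and $t\,\fd(f)\le\Ent(\QQ|\PP)$.
\end{lemma}

\begin{proof}
The first bound follows from convexity and stationarity. For the second, fix a finite set $\mathcal{B}$ of edges, and put $g=\sqrt f+\epsilon$ and $V=-\sum_{b\in\mathcal{B}}c_b\nabla_bg/g$. Reversibility and the arithmetic-geometric mean inequality give $\nu(V\psi^2)\le\frac12\sum_b\nu(c_b(\nabla_b\psi)^2)$ for every $\psi\in L^2(\nu)$. By the Feynman--Kac formula, $\E\exp\int_0^tV(\eta(t'))dt'\le1$. The entropy inequality then gives $t\,\nu(fV)\le\Ent(\QQ|\PP)$. Finally, $\nu(fV)\ge\sum_{b\in\mathcal{B}}\fd_b(f)-C\epsilon|\mathcal{B}|$. Let $\epsilon\to0$, and let $\mathcal{B}$ increase to all edges.
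\end{proof}

We also need a crude decomposition of long exchanges. Let $x,y$ be at graph distance $n$, and let $v$ be a midpoint of a geodesic between them. Apply the identity of transpositions $(xy)=(xv)(vy)(xv)$ recursively. This writes $(xy)$ as a product of $k\le Cn^2$ exchanges along edges $b_1,\dots,b_k$ of the geodesic. Every partial product $\varpi_j$ is a product of $O(1+\log n)$ transpositions, each of which changes Gibbs weights by a bounded factor. Thus
\begin{equation}\label{eq:path}
\nabla_{xy}F=\sum_{j=1}^k(\nabla_{b_j}F)\circ\varpi_j,\qquad \frac{d(\nu\circ\varpi_j^{-1})}{d\nu}\le Cn^C.
\end{equation}
The derivative here is a local function which does not depend on $\nu$ or on its chemical potential.

\subsection{An Observable for the Chemical Potential}
Let $L:=2R+1$, and fix a coset of $L\Z^2$. Given $\eta$, \emph{mark} each site $y$ of the coset independently, with probability
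\[
s_y:=e^{\eta_yE_y-B}\in[e^{-2B},1].
\]
Under $\nu\in\cG(\lambda)$, the spins of the coset are independent given all other spins, with odds $e^{\lambda-E_y}$. The marking cancels the factor $e^{-E_y}$, which gives the following property.
\begin{equation}\label{eq:iid}
\parbox{0.84\textwidth}{Given the set of marked sites and all unmarked spins, the marked spins are independent Bernoulli variables with parameter $u(\lambda)$.}
\end{equation}
Enumerate $L\Z^2=\{y_1,y_2,\dots\}$ in order of nondecreasing norm. Let $Y_x$ be the first marked site in the list $x+y_1,x+y_2,\dots$, and define
\[
h_x(\eta):=\E[\eta_{Y_x}\,|\,\eta]\in[0,1].
\]

\begin{lemma}\label{lem:h}
The following hold for every $\lambda$ and every $\nu\in\cG(\lambda)$.
\begin{enumerate}[label=(\roman*)]
\item $|h_x(\eta^y)-h_x(\eta)|\le Ce^{-c|x-y|}$.
\item If $0\le\alpha_x\le\epsilon$ and $\sum_x\alpha_x=1$, then $\nu(|\sum_x\alpha_xh_x-u(\lambda)|>\delta)\le Ce^{-c(\delta)/\epsilon}$.
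\item There are continuous functions $\theta^i_{x,b}$, independent of $\nu$, with $\|\theta^i_{x,b}\|_\infty\le Ce^{-c\,\dist(x,b)}$, such that for finite $\lambda$ and all $F\in L^1(\nu)$,
\begin{equation}\label{eq:div}
\frac1L\,\nu\big((h_{x+Le_i}-h_x)F\big)=\sum_b\nu\big(\theta^i_{x,b}\nabla_bF\big).
\end{equation}
If $H$ is translation invariant, then $h$ and $\theta$ are translation covariant.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniformly in $\eta$, the variable $|Y_x-x|$ has an exponential tail. A flip at $y$ only affects marks within distance $R$ of $y$, and (i) follows.

For (ii), we treat each coset separately. Up to a uniform error $Ce^{-ck}$, we may replace $h_x-u$ by $\E[(\eta_{Y_x}-u)1_{|Y_x-x|\le k}|\eta]$. The weighted sum is then the conditional expectation of $\sum_y\alpha'_y(\eta_y-u)$. Here $y$ runs over marked sites, the weights depend only on the marks, $\alpha'_y\le Ck^2\epsilon$ and $\sum_y\alpha'_y\le1$. By Jensen's inequality, \eqref{eq:iid} and Hoeffding's lemma, its moment generating function at $a$ is at most $e^{Ca^2k^2\epsilon}$. Choose $k=k(\delta)$ and apply Chebyshev's inequality.

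For (iii), write
\[
h_{x+Le_i}-h_x=\sum_{y\ne y'}q_{yy'}\,(\eta_{y'}-\eta_y),\qquad q_{yy'}:=\PP(Y_x=y,\ Y_{x+Le_i}=y'\,|\,\eta).
\]
The function $q_{yy'}$ is local, and at most $Ce^{-c|y-x|-c|y'-x|}$. It equals $s_ys_{y'}$ times a function which does not depend on $\eta_y,\eta_{y'}$. The measure $q_{yy'}\nu$ is therefore invariant under the exchange of $y$ and $y'$, so that
\[
\nu\big(q_{yy'}(\eta_{y'}-\eta_y)F\big)=-\tfrac12\nu\big(q_{yy'}(\eta_{y'}-\eta_y)\nabla_{yy'}F\big).
\]
Insert \eqref{eq:path} and change variables by $\varpi_j$. The polynomial losses are absorbed by the decay of $q_{yy'}$.
\end{proof}

By (ii), for translation invariant $H$ and $m\in\cC$, the law under $m$ of a spread-out average of $h$ approximates the law of $u(\lambda)$ under $w_m$, uniformly in $m$. Hence $m\mapsto w_m$ is well defined, affine and continuous.

Combining \eqref{eq:div} and \eqref{eq:hell}, we obtain the following bound for a density $f$, a bounded function $g$ and a finitely supported vector field $a$:
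\begin{equation}\label{eq:basic}
\Big|\nu\Big(fg\sum_{x,i}a_i(x)(h_{x+Le_i}-h_x)\Big)\Big|\le C\sum_{x,b}|a(x)|e^{-c\,\dist(x,b)}\big(\|g\|_\infty\fd_b(f)^{1/2}+\|\nabla_bg\|_\infty\big).
\end{equation}
Finally, fix a smooth radial $\kappa\ge0$ of integral one, supported in $\{1\le|x|\le2\}$, and set
\[
\kappa_s(x):=e^{-2s}\kappa(e^{-s}x),\qquad U_s:=\sum_x\kappa_s(x)h_x .
\]
Then $\sum_x\kappa_s(x)=1+O(e^{-s})$, and $\|\nabla_bU_s\|_\infty\le Ce^{-2s}$ by Lemma \ref{lem:h}(i).

\section{Replacement Estimate on Annuli}\label{sec:repl}

We return to the setting of \eqref{eq:gen}, and first define the two conductivities.

For a pair $\mathbf{F}=(F^1,F^2)$ of local functions and $p\in\R^2$, let
\[
V^{\mathbf{F}}_p:=\frac12\sum_jc_j\Big[p_j(\eta_0-\eta_{e_j})+\sum_ip_i\nabla_{0,e_j}\Gamma_{F^i}\Big]^2.
\]
A \emph{cycle} is a finite family $(\psi_b)$ of local functions with $\sum_b\nabla_b^*\psi_b=0$. A pair $\vartheta=(\vartheta^1,\vartheta^2)$ is \emph{admissible} if each $\vartheta^i_b$ equals $\theta^i_{0,b}+\psi^i_b$ for some cycle $\psi^i$. In that case \eqref{eq:div} remains true with $\tau_x\vartheta^i_{b-x}$ in place of $\theta^i_{x,b}$. For any summable family $(\vartheta_b)$ we write $\bar\vartheta_j:=\sum_x\tau_{-x}\vartheta_{x,x+e_j}$, and for an admissible pair we put
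\[
W^\vartheta_p:=2\sum_jc_j^{-1}\Big[\sum_ip_i\bar\vartheta^i_j\Big]^2.
\]
With the inner suprema running over $\nu\in\cG(\lambda)$ and $|p|=1$, define
\begin{equation}\label{eq:two}
\sigma^{\lo}(\lambda):=\inf_{\mathbf{F}}\ \sup_{\nu,p}\nu(V^{\mathbf{F}}_p),\qquad
\sigma^{\up}(\lambda):=\sup_\vartheta\frac{u(\lambda)^2(1-u(\lambda))^2}{\sup_{\nu,p}\nu(W^\vartheta_p)}.
\end{equation}
By compactness, the inner suprema are upper semicontinuous in $\lambda$. Thus $\sigma^{\lo}$ is upper semicontinuous and at most $Cu(1-u)$, while $\sigma^{\up}$ is lower semicontinuous and positive.

Let $\Psi^{\up},\cI^{\up}$ and $\Psi^{\lo},\cI^{\lo}$ be given by \eqref{eq:rate} with these conductivities, with one change. We set $\cI^{\lo}=\infty$ outside the closed convex hull $\cC_0$ of those Gibbs measures which are unique at their finite chemical potential.

\begin{theorem}\label{thm:partial}
For every lattice gas as in \eqref{eq:gen} and every $\mu\in\cG(\lambda_0)$, the upper bound of Theorem \ref{thm:main} holds with $\cI^{\up}$, and the lower bound holds with $\cI^{\lo}$. Moreover, all limit points of $\frac{\log t}{t}\log\PP(T_A>t)$ lie between $-\pi\Psi^{\lo}(-\infty)^2$ and $-\pi\Psi^{\up}(-\infty)^2$.
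\end{theorem}

\noindent\textbf{Overview of the proof.} By Lemma \ref{lem:DV}, a deviation of cost $O(t/\log t)$ produces a density with entropy $o(t)$ and Dirichlet form $O(1/\log t)$. The entropy bound fixes $U_s$ at the scale $e^s=\sqrt t$, and the Dirichlet form limits how fast $U_s$ can change with $s$. This gives the upper bounds in Section \ref{sec:upper}. The lower bounds follow in Section \ref{sec:lower} from an external potential which varies on the same logarithmic scale. For the sharp constant in the upper bound, we need to know that $U_s$ determines the local state at typical points of its annulus.

\begin{lemma}\label{lem:repl}
Let $\mathcal{W}(v,\omega,\eta)$ be continuous in $v\in\R$, $1\le|\omega|\le2$ and $\eta\in X$. Suppose that $\nu(\mathcal{W}(u(\lambda),\omega,\cdot))\le0$ for all $\omega$, all $\lambda\in[-\infty,\infty]$ and all $\nu\in\cG(\lambda)$. Then
\[
\limsup_{s\to\infty,\ \fd(f)\to0}\ \sum_x\kappa_s(x)\,\mu\big(f\,\mathcal{W}(U_s,e^{-s}x,\tau_x\eta)\big)\le0 .
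\]
\end{lemma}

\begin{proof}
As in \cite{FGH25}, local averaging gives a bound which holds for \emph{every} edge $b$:
\begin{equation}\label{eq:typical}
\sum_x\kappa_s(x)\,\fd_{b+x}(f)\le Ce^{-2s}\fd(f).
\end{equation}

\emph{Step 1: Two blocks.} Let $\ell$ be a multiple of $L$, and let $A_x$ be the average of $h$ over $x+[0,\ell)^2$. Take $z\in L\Z^2$ with $|z|\le4e^s$. Join each point $y$ of the block to $y+z$ by one horizontal and one vertical segment, in steps of length $L$. This expresses $g:=A_{x+z}-A_x$ as a sum of the type appearing in \eqref{eq:basic}, and we apply that bound with the same $g$.

By Lemma \ref{lem:h}(i), $\|\nabla_bg\|_\infty$ is $O(\ell^{-2})$ and decays exponentially away from the two blocks. Each path has $O(\ell)$ points in the blocks, so these terms contribute $O(1/\ell)$. Each path has length $O(e^s)$, so by \eqref{eq:typical} the other terms contribute $O(\fd(f)^{1/2})$ after averaging over $x$. Therefore
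\[
\sum_x\kappa_s(x)\,\mu\big(f(A_{x+z}-A_x)^2\big)\le C\big(\fd(f)^{1/2}+\ell^{-1}\big).
\]
For $e^s\ge\ell$ we have $U_s=\sum_{z\in L\Z^2}L^2\kappa_s(x+z)A_{x+z}+O(\ell e^{-s})$. These weights are $O(e^{-2s})$ and sum to $1+O(e^{-s})$. Jensen's inequality now gives
\begin{equation}\label{eq:2block}
\sum_x\kappa_s(x)\,\mu\big(f(A_x-U_s)^2\big)\le C\big(\fd(f)^{1/2}+\ell^{-1}+\ell e^{-s}\big).
\end{equation}

\emph{Step 2: Identification of the limit.} Sample $\eta$ from $f\mu$, and independently $x$ from the normalised weights $\kappa_s$. Let $(v,\omega,\zeta)$ be a limit in law of $(U_s,e^{-s}x,\tau_x\eta)$ along a sequence with $s\to\infty$ and $\fd(f)\to0$. For smooth $g$ and local $F$, \eqref{eq:hell} gives
\[
\big|\mu\big(f\,g(U_s,e^{-s}x)\,\tau_x\nabla_b^*F\big)\big|\le C_{g,F}\big(\fd(f)^{1/2}+e^{-2s}\big).
\]
By \eqref{eq:georgii}, the conditional law of $\zeta$ given $(v,\omega)$ is therefore in $\cC$. By \eqref{eq:2block}, $\E(A_0(\zeta)-v)^2\le C/\ell$. Letting $\ell\to\infty$ and using Lemma \ref{lem:h}(ii), we see that this conditional law lies in $\cG(\lambda)$ with $u(\lambda)=v$. Hence $\E\,\mathcal{W}(v,\omega,\zeta)\le0$.
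\end{proof}

\section{Entropy Dissipation Across Scales}\label{sec:upper}

Since $\partial_s\kappa_s=-\nabla\cdot(x\kappa_s)$, summation by parts gives
\begin{equation}\label{eq:dU}
\partial_sU_s=\frac1L\sum_{x,i}x_i\kappa_s(x)\,(h_{x+Le_i}-h_x)+O(e^{-s}),
\end{equation}
uniformly in $\eta$. The field $x\kappa_s(x)$ has bounded $\ell^2$ norm, and $\ell^1$ norm $O(e^s)$. Hence \eqref{eq:basic} yields, for smooth $G$ and $s\ge0$,
\begin{equation}\label{eq:crude}
\Big|\frac{d}{ds}\nu\big(fG(U_s)\big)\Big|\le C_G\big(\fd(f)^{1/2}+e^{-s}\big).
\end{equation}
This holds in the generality of Section \ref{sec:prelim}, and with the annuli centred at any site. In the translation invariant case we now prove a sharp version.

\begin{proposition}\label{prop:energy}
Let $f_t$ be densities with respect to $\mu$, along a sequence $t\to\infty$. Suppose that $\Ent(f_t\mu|\mu)=o(t)$, that $\fd(f_t)\to0$, and that $f_t\mu\to m$. Then $m\in\cC$ and
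\[
\liminf_t\ \fd(f_t)\log t\ge\cI^{\up}(m).
\]
\end{proposition}

\begin{proof}
That $m\in\cC$ follows from \eqref{eq:hell} and \eqref{eq:georgii}. Let $\varphi\in C_c^\infty(\R)$ be nonnegative with $\varphi^2<\sigma^{\up}$, and let $\psi(\lambda):=\int_{\lambda_0}^\lambda\varphi$. By lower semicontinuity, $\sqrt{\sigma^{\up}}$ is an increasing limit of such functions. It is therefore enough to prove the lower bound $\pi\int\psi^2dw_m$.

Define $G$ by $G(u(\lambda))=\psi(\lambda)^2$. It is constant near $0$ and near $1$, and we extend it to $\R$ by these constants. Put $y(s):=\mu(fG(U_s))$, where $f=f_t$.

\emph{Step 1: Choice of flows.} By \eqref{eq:two} and compactness, there are finitely many admissible pairs $\vartheta^k$ and a smooth partition of unity $\chi_k$ on $u(\operatorname{supp}\varphi)$ with the following property. Whenever $\chi_k(u(\lambda))>0$, $\nu\in\cG(\lambda)$ and $|p|=1$,
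\[
\varphi(\lambda)^2\,\nu(W_p^{\vartheta^k})\le u(\lambda)^2(1-u(\lambda))^2.
\]
Set $Z_j(v,p,\eta):=G'(v)\sum_{k,i}\chi_k(v)p_i\bar\vartheta_j^{k,i}(\eta)$. We have $G'(u)u(1-u)=2\psi\varphi$, so by convexity
\begin{equation}\label{eq:Z}
\nu\Big(\sum_jc_j^{-1}Z_j(u(\lambda),p,\cdot)^2\Big)\le2G(u(\lambda)),\qquad\lambda\in[-\infty,\infty],\ \nu\in\cG(\lambda).
\end{equation}

\emph{Step 2: The differential inequality.} Split $G'=\sum_kG'\chi_k$. Use \eqref{eq:dU}, and then \eqref{eq:div} with the flow $\vartheta^k$ in the $k$-th term. This gives
\[
y'(s)=\sum_{k,i,x,b}x_i\kappa_s(x)\,\mu\Big(\tau_x\vartheta^{k,i}_{b-x}\,\nabla_b\big[(G'\chi_k)(U_s)f\big]\Big)+O(e^{-s}).
\]
Moving $(G'\chi_k)(U_s)$ outside $\nabla_b$ costs $O(e^{-s})$, because $\nabla_bU_s=O(e^{-2s})$. Next we replace $x_i\kappa_s(x)$ by its value at the base point of $b$. The flows decay exponentially, so the errors in the coefficients have $\ell^2$ norm $O(e^{-s})$. By \eqref{eq:hell}, this also costs $O(e^{-s})$. We arrive at
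\[
y'(s)=\sum_{x,j}|x|\kappa_s(x)\,\mu\Big(Z_j\big(U_s,\tfrac{x}{|x|},\tau_x\eta\big)\nabla_{x,x+e_j}f\Big)+O(e^{-s}).
\]
The part of the Dirichlet form carried by scale $s$ is
\[
\mathfrak{e}(s):=2\pi\sum_{x,j}|x|^2\kappa_s(x)\,\fd_{x,x+e_j}(f).
\]
Since $2\pi\int_\R|x|^2\kappa_s(x)ds=1$ for $x\ne0$, we have $\int\mathfrak{e}(s)ds\le\fd(f)$. Write $\nabla_bf=\nabla_b\sqrt f\,(2\sqrt f+\nabla_b\sqrt f)$ and apply the Cauchy--Schwarz inequality:
\[
|y'(s)|\le\Big(\frac{\mathfrak{e}(s)}{\pi}\Big)^{1/2}\Big(4\sum_{x,j}\kappa_s(x)\,\mu\Big(f\,\frac{Z_j(U_s,x/|x|,\tau_x\eta)^2}{c_j(\tau_x\eta)}\Big)+C\fd(f)^{1/2}\Big)^{1/2}+Ce^{-s}.
\]
Fix $\delta>0$. By \eqref{eq:Z} and Lemma \ref{lem:repl}, the second bracket is at most $8(y(s)+\delta)$, provided that $s\ge s_0$ and that $s_0$ and $t$ are large enough. For such $s$,
\[
\Big|\frac{d}{ds}\sqrt{y(s)+\delta}\Big|\le\Big(\frac{2\mathfrak{e}(s)}{\pi}\Big)^{1/2}+C\delta^{-1/2}e^{-s}.
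\]

\emph{Step 3: Integration.} Integrating from $s_0$ to $s_1:=\frac12\log t$ gives
\[
\sqrt{y(s_0)}\le\sqrt{y(s_1)+\delta}+\Big(\frac{\fd(f_t)\log t}{\pi}\Big)^{1/2}+C\delta^{-1/2}e^{-s_0}.
\]
By Lemma \ref{lem:h}(ii), a fixed deviation of $U_{s_1}$ from $u(\lambda_0)$ has $\mu$-probability at most $Ce^{-ct}$. The entropy of $f_t\mu$ is $o(t)$ and $G(u(\lambda_0))=0$, so $y(s_1)\to0$ as $t\to\infty$. Also $y(s_0)\to m(G(U_{s_0}))$, which tends to $\int\psi^2dw_m$ as $s_0\to\infty$. Finally, let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:partial}]
Since $\mathcal{P}(X)$ is compact, it suffices to prove the bound on small balls around each $m$. We use a metric whose balls are convex. Suppose that, along a sequence $t\to\infty$, balls $B_t$ shrinking to $m$ satisfy $\PP(\Pi_t\in B_t)\ge e^{-at/\log t}$. Apply Lemma \ref{lem:DV} to $\PP(\,\cdot\,|\,\Pi_t\in B_t)$. We obtain densities with $f_t\mu\to m$, entropy $o(t)$ and $\fd(f_t)\le a/\log t$. By Proposition \ref{prop:energy}, $a\ge\cI^{\up}(m)$, as required.

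On $\{T_A>t\}$ we have $\Pi_t(\eta_x)=0$ for $x\in A$. This defines a closed set, which meets $\cC$ only in the point mass at the empty configuration. The upper bound for $T_A$ follows.
\end{proof}

\section{Regular Fluctuations and the Lower Bounds}\label{sec:lower}

Fix $\lambda_1\in\R$ and $\epsilon,r_0\in(0,1)$, and put $N:=t^{(1-\epsilon)/2}$. We construct a potential which changes the chemical potential from $\lambda_0$ outside radius $N$ to $\lambda_1$ inside radius $N^{r_0}$.

Let $I$ be the closed interval between $\lambda_0$ and $\lambda_1$. By upper semicontinuity, there is a smooth $\varphi>0$ with $\varphi^2>\sigma^{\lo}$ on $I$ and $(\int_I\varphi)^2<\Psi^{\lo}(\lambda_1)^2+\epsilon$. Choose a smooth $\gamma:\R\to I$, equal to $\lambda_1$ on $(-\infty,r_0]$ and to $\lambda_0$ on $[1,\infty)$, such that
\[
\int\varphi(\gamma(r))^2\gamma'(r)^2dr\le\frac{\Psi^{\lo}(\lambda_1)^2+\epsilon}{1-r_0}.
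\]
This is achieved by making $r\mapsto\int^{\gamma(r)}\varphi$ almost linear on $[r_0,1]$. By \eqref{eq:two} and compactness, there are finitely many pairs $\mathbf{F}_k$ and a smooth partition of unity $\chi_k$ on $I$ such that $\nu(V_p^{\mathbf{F}_k})\le\varphi(\lambda)^2|p|^2$ whenever $\chi_k(\lambda)>0$ and $\nu\in\cG(\lambda)$. Define
\[
\lambda_t(x):=\gamma\Big(\frac{\log|x|}{\log N}\Big),\qquad
\Phi_t:=\sum_x(\lambda_t(x)-\lambda_0)\eta_x+\sum_{x,i,k}\partial_i\lambda_t(x)\,\chi_k(\lambda_t(x))\,\tau_xF^i_k,
\]
with $\lambda_t(0):=\lambda_1$. Then $\Phi_t$ is local, $|\Phi_t|\le CN^2$ and $\sup_b\|\nabla_b\Phi_t\|_\infty\to0$.

We say that a family $m_t$ of probability measures is in \emph{local equilibrium} if the following holds. Whenever $N^{r_0}\le|x_t|\le N$ and $\lambda_t(x_t)\to\lambda$ along a sequence, every limit point of $m_t\circ\tau_{x_t}^{-1}$ lies in $\cG(\lambda)$.

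\begin{lemma}\label{lem:cost}
If $m_t$ is in local equilibrium, then
\[
\limsup_{t\to\infty}\ \frac{\log t}{8}\sum_bm_t\big(c_b(\nabla_b\Phi_t)^2\big)\le\pi\,\frac{\Psi^{\lo}(\lambda_1)^2+\epsilon}{(1-\epsilon)(1-r_0)}.
\]
\end{lemma}

\begin{proof}
Let $b=(x,x+e_j)$. Then $\nabla_b\Phi_t=0$ unless $\frac12N^{r_0}\le|x|\le2N$. In this range, with $p=\nabla\lambda_t(x)$, Taylor's formula gives
\[
\nabla_b\Phi_t=\sum_k\chi_k(\lambda_t(x))\,\tau_x\Big[p_j(\eta_0-\eta_{e_j})+\sum_ip_i\nabla_{0,e_j}\Gamma_{F_k^i}\Big]+O\Big(\frac1{|x|^2\log t}\Big).
\]
The squares of the errors sum to $o(1/\log t)$. By convexity, local equilibrium and compactness, the main terms contribute at most $\frac14(\varphi(\lambda_t(x))^2+o(1))|p|^2$ to $\frac18\sum_jm_t(c_b(\nabla_b\Phi_t)^2)$, uniformly in $x$. In polar coordinates,
\[
\sum_x\varphi(\lambda_t(x))^2|\nabla\lambda_t(x)|^2=\frac{2\pi+o(1)}{\log N}\int\varphi(\gamma)^2\gamma'^2\,dr,
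\]
and $\log t/\log N=2/(1-\epsilon)$.
\end{proof}

The \emph{tilted dynamics} has rates $c_be^{\nabla_b\Phi_t/2}$. It is reversible for $\nu_t:=e^{\Phi_t}\mu/\mu(e^{\Phi_t})$, which is a Gibbs measure at chemical potential $\lambda_0$ for the Hamiltonian $H-\Phi_t$. These Hamiltonians satisfy the assumptions of Section \ref{sec:prelim} uniformly in $t$. The next lemma does not rely on any estimate of the relaxation time.

\begin{lemma}\label{lem:relax}
Run the tilted dynamics for a time $\alpha t$, with $\alpha>0$ fixed, from a law whose density with respect to $\nu_t$ is at most $e^{CN^2}$. Let $m_t$ be the time-averaged law. If $x_t\in\Z^2$ and $\lambda_t(x_t)\to\lambda$, then every limit point of $m_t\circ\tau_{x_t}^{-1}$ lies in $\cG(\lambda)$.
\end{lemma}

\begin{proof}
Write $m_t=f_t\nu_t$. By Lemma \ref{lem:DV} for the tilted dynamics, $\Ent(m_t|\nu_t)\le CN^2=o(t)$ and $\fd(f_t)\le Ct^{-\epsilon}$. Let $\tilde U_s$ be the observable $U_s$ built from $H-\Phi_t$ and centred at $x_t$, and let $G(v)=(v-u(\lambda_0))^2$. As in Step 3 of Proposition \ref{prop:energy}, $m_t(G(\tilde U_{s_1}))\to0$ for $s_1=\frac12\log t$. Integrating \eqref{eq:crude}, we get
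\begin{equation}\label{eq:pin}
m_t\big(G(\tilde U_{s})\big)\le o(1)+Ct^{-\epsilon/2}\log t+Ce^{-s}\qquad\text{for each fixed }s.
\end{equation}
Seen from $x_t$, the Hamiltonian $H-\Phi_t$ converges locally to $H':=H-(\lambda-\lambda_0)\sum_x\eta_x$. The observables $\tilde U_s$ converge uniformly to those built from $H'$. By \eqref{eq:hell} and \eqref{eq:georgii}, any limit point is a mixture of measures in $\cG(\lambda')$. Such a measure is Gibbs for $H'$ at chemical potential $\lambda'-\lambda+\lambda_0$. Letting $s\to\infty$ in \eqref{eq:pin} and using Lemma \ref{lem:h}(ii), we find that $\lambda'=\lambda$ almost surely.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:partial}]
\emph{Step 1: The occupation measure.} The function $\cI^{\lo}$ is continuous on $\cC_0$. It is thus enough to consider neighbourhoods of finite mixtures $m=\sum_k\alpha_k\mu_{\lambda_k}$, where $\cG(\lambda_k)=\{\mu_{\lambda_k}\}$ and $k\ge1$.

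Divide $[0,t]$ into intervals of lengths $\alpha_kt$. Let $\QQ$ be the law of the process which starts from $\mu$ and follows, on the $k$-th interval, the tilted dynamics with inner chemical potential $\lambda_k$. On each interval, the supremum of the density with respect to the reversible measure does not increase. At each switching time it changes by a factor of at most $e^{CN^2}$. Lemma \ref{lem:relax} therefore applies on every interval.

Only finitely many rates have been changed, and $xe^x-e^x+1\sim x^2/2$ as $x\to0$. Girsanov's formula and Lemma \ref{lem:cost} give
\begin{equation}\label{eq:girsanov}
\limsup_{t\to\infty}\frac{\log t}{t}\Ent(\QQ|\PP)\le\frac{\cI^{\lo}(m)+\pi\epsilon}{(1-\epsilon)(1-r_0)}.
\end{equation}
Let $\Pi^k$ be the occupation measure of the $k$-th interval. By the upper bound, the event that $\Pi^k$ is at a fixed positive distance from $\cC$ has $\PP$-probability superexponentially small at speed $t/\log t$. By \eqref{eq:girsanov} and the entropy inequality, its $\QQ$-probability tends to zero. Every limit in law of $\Pi^k$ under $\QQ$ is thus a random element $m'$ of $\cC$.

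By Lemma \ref{lem:relax} with $x_t=0$, the mean of $m'$ is $\mu_{\lambda_k}$. Since $m'\mapsto w_{m'}$ is affine and continuous, $w_{m'}=\delta_{\lambda_k}$ almost surely, and so $m'=\mu_{\lambda_k}$. Hence $\Pi_t\to m$ in $\QQ$-probability. We conclude by applying the inequality $\log\PP(E)\ge-(\Ent(\QQ|\PP)+\log2)/\QQ(E)$, and letting $\epsilon,r_0\to0$.

\emph{Step 2: The hitting time.} Choose $a\ge1$ with $A\subset\{|x|\le a\}$, and set
\[
g(x):=1\wedge\frac{\log_+(|x|/a)}{\log(N^{r_0}/4a)},\qquad \psi:=e^{\Phi_t/2}\prod_{x:\,\eta_x=1}g(x).
\]
The local function $\psi$ vanishes when $A$ contains a particle, and $\|\psi\|_\infty^2\le e^{CN^2}\mu(\psi^2)$. Apply the Feynman--Kac formula with the potential $-n1_{\{A\text{ is not empty}\}}$, use Jensen's inequality for the spectral measure of $\psi$, and let $n\to\infty$. This gives
\[
\PP(T_A>t)\ge e^{-CN^2}\exp\big(-t\,\fd(f)\big),\qquad f:=\psi^2/\mu(\psi^2).
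\]
Consider an edge $b=\{x,y\}$ which meets $\{|x|<\frac13N^{r_0}\}$. Comparing with the configuration in which $x$ and $y$ are both empty, we find $\fd_b(f)\le Ce^{\lambda_1}(g(x)-g(y))^2$, with $C$ independent of $\lambda_1$. These edges contribute at most $Ce^{\lambda_1}/(r_0\log N)$ in total.

On all other edges $g=1$, so that $\fd_b(f)=\frac{1+o(1)}8\mu(fc_b(\nabla_b\Phi_t)^2)$. The measures $f\mu$ are in local equilibrium, as one sees by passing to the limit in their single-site conditional probabilities. Lemma \ref{lem:cost} therefore applies. Let $t\to\infty$, then $\lambda_1\to-\infty$, and finally $\epsilon,r_0\to0$.
\end{proof}

\section{Closed Forms at a Regular Chemical Potential}\label{sec:closed}

In this section $\lambda$ is regular, $\mu=\mu_\lambda$ and $u=u(\lambda)$. Norms and inner products are those of $L^2(\mu)$, and constants may depend on $\lambda$. Being the unique Gibbs measure, $\mu$ is translation invariant and has trivial tail, so it is mixing under every nonzero shift.

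A \emph{form} is a pair $\xi=(\xi_1,\xi_2)\in L^2(\mu)^2$, extended to all edges by $\xi_{x,x+e_j}:=\tau_x\xi_j$. It is \emph{closed} if every box admits a potential $F\in L^2(\mu)$, meaning that $\nabla_bF=\xi_b$ for all edges of the box. The increments $\nabla_{xy}F$ then do not depend on the box or on the choice of potential. Examples are the \emph{exact} forms $(\nabla_{0,e_j}\Gamma_F)_j$ with $F$ local, and the \emph{linear} forms $\xi^p:=(p_j(\eta_0-\eta_{e_j}))_j$.

\begin{theorem}\label{thm:closed}
Every closed form is the sum of a linear form and an $L^2(\mu)$-limit of exact forms.
\end{theorem}

The general plan, namely to localise a potential and average its translates, is that of \cite{Va93,VY97}. We first subtract a linear form to make the potential sublinear. We then construct a potential of small variance, which replaces the spectral gap estimate. Finally, we localise it by means of a resolvent.

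\begin{lemma}\label{lem:sub}
For every closed $\xi$ there is $p\in\R^2$ such that the potentials of $\xi-\xi^p$ satisfy
\[
\sup_{|x-y|\le n}\|\nabla_{xy}F\|=o(n).
\]
\end{lemma}

\begin{proof}
The identity $(xy)=(xv)(vy)(xv)$ gives $\|\nabla_{xy}F\|\le C\|\nabla_{xv}F\|+C\|\nabla_{vy}F\|$. It therefore suffices to consider $x=0$ and $y=nLe_i$.

Mark the sites of the line $L\Z e_i$ as in Section \ref{sec:prelim}, and condition on $0$ being marked. Let $Y$ be the next marked site in the direction $e_i$, and put $\Xi:=\nabla_{0Y}F$. This is square integrable, by \eqref{eq:path} and the uniform exponential tail of $|Y|$ given $\eta$.

Let $\mathsf{T}$ be the map which exchanges the spins at $0$ and $Y$, keeps the marks, and then moves the origin to $Y$. It preserves $\eta_0$. Call the marks together with the unmarked spins the background. By \eqref{eq:iid}, on each event $\{\eta_0=a\}$ the map $\mathsf{T}$ is a product of two maps. One is the induced shift of the background, which is ergodic. The other is the Bernoulli shift of the sequence of marked spins other than $\eta_0$. Hence $\mathsf{T}$ is measure preserving and ergodic on each of these two events.

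Let $\beta_a:=\E[\Xi\,|\,\eta_0=a]$. For the linear form $\xi^p$ we have $\Xi=(\eta_0-\eta_Y)\,p\cdot Y$, and so $\beta_1-\beta_0=p_i\E|Y|$. After subtracting a suitable $\xi^p$ from $\xi$, we may thus assume that $\beta_0=\beta_1=:\beta$ in each of the two directions. Put $S_k:=\sum_{j<k}\Xi\circ\mathsf{T}^j$. The pointwise and maximal ergodic theorems show that $M_n:=\max_{k\le n}|S_k-k\beta|$ is $o(n)$ in $L^2$.

Suppose now that $y$ is the $k$-th marked site after $0$, so that $k\le n$. Carrying the spin at $0$ forward for $k$ steps from $\eta$, or for $k-1$ steps from $\eta^{0y}$, leads to the same configuration. Thus
\[
|\nabla_{0y}F(\eta)|=|S_k(\eta)-S_{k-1}(\eta^{0y})|\le M_n(\eta)+M_n(\eta^{0y})+|\beta|.
\]
When $0$ and $y$ are both marked, $\eta$ and $\eta^{0y}$ have the same law jointly with the marks. Given $\eta$, this event has probability at least $e^{-4B}$. The claim follows.
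\end{proof}

\begin{lemma}\label{lem:var}
Let $\xi$ be closed, with sublinear potentials in the sense of Lemma \ref{lem:sub}. Then there are $G=G_\ell\in L^2(\mu)$ such that, as $\ell\to\infty$,
\[
\|G\|^2=o(\ell^4),\qquad \sup_{b\subset\Lambda_\ell}\|\nabla_bG-\xi_b\|\to0.
\]
\end{lemma}

\begin{proof}
We imitate the heat-bath dynamics by a conservative one, which trades particles with distant reservoirs. The small parameter $\delta>0$ will be fixed in Step 2.

\emph{Step 1: Reservoirs.} Partition $\Lambda_{2\ell}$ into the core $C_0:=\Lambda_\ell$ and the shells $C_j:=\Lambda_{\ell+j}\setminus\Lambda_{\ell+j-1}$, $1\le j\le\ell$. Call $y\in L\Z^2$ \emph{free} if all other sites of $y+\Lambda_R$ are empty. These neighbourhoods are disjoint, and $y$ is free with probability at least $c>0$ given all spins outside its neighbourhood. At a free site $E_y=0$, so given the other spins, the free spins are independent Bernoulli variables with parameter $u$.

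Choose disjoint sets $V_j\subset L\Z^2\cap(\Lambda_{K\ell}\setminus\Lambda_{3\ell})$ with $|V_j|=\lceil2/(c\delta)\rceil|C_j|$. This is possible for a constant $K=K(\delta)$. Let $S_j$ be the set of free sites in $V_j$, and let $n_j$ be the number of particles in $C_j\cup S_j$. Let $\mathcal{K}$ be the $\sigma$-field generated by the $n_j$ and by the spins outside $\Lambda_{2\ell}\cup\bigcup_jS_j$. By Hoeffding's inequality and a union bound, the $\mathcal{K}$-measurable event
\[
\Omega:=\big\{|S_j|\ge|C_j|/\delta\ \text{ and }\ \big|n_j/|S_j|-u\big|\le2\delta\ \text{ for all }j\big\}
\]
has probability tending to one.

On $\Omega$, let $\mu'$ be the conditional law of the spins in $\Lambda_{2\ell}$ given $\mathcal{K}$. Suppose that $x\in C_j$, and that $C_j\setminus\{x\}$ holds $n$ particles. Counting the arrangements in $S_j$, we find that the conditional odds of $\eta_x=1$ under $\mu'$ are
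\begin{equation}\label{eq:odds}
z_j(n)\,e^{-E_x},\qquad z_j(n):=\frac{n_j-n}{|S_j|-n_j+n+1}.
\end{equation}
Here $|z_j(n)-e^\lambda|\le C\delta$ and $|z_j(n+1)-z_j(n)|\le C\delta/|C_j|$.

Let $F$ be a potential on $\Lambda_{K\ell}$, and let $\bar F$ be its average over all permutations of the spins within each $S_j$. Given $\mathcal{K}$, this is a function of the spins in $\Lambda_{2\ell}$. For $b\subset C_0$, the function $\nabla_b\bar F$ is the conditional expectation of $\xi_b$ given $\mathcal{K}$ and these spins. By stationarity and martingale convergence,
\begin{equation}\label{eq:barF}
\sup_{b\subset C_0}\|1_\Omega\nabla_b\bar F-\xi_b\|\to0 .
\end{equation}
Let $D'_x$ denote the increment under a flip at $x\in C_j$, with $\mathcal{K}$ held fixed. Then $D'_x\bar F$ is the conditional expectation of the average of $\nabla_{xy}F$ over those $y\in S_j$ with $\eta_y\ne\eta_x$. On $\Omega$ there are at least $c_\delta|V_j|$ such sites. By sublinearity,
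\begin{equation}\label{eq:small}
\sum_{x\in\Lambda_{2\ell}}\|1_\Omega D'_x\bar F\|^2\le C_\delta\sum_j\sum_{x\in C_j}\frac1{|V_j|}\sum_{y\in V_j}\|\nabla_{xy}F\|^2=o(\ell^4).
\end{equation}

\emph{Step 2: Coupling.} Let $P_t$ be the heat-bath semigroup of $\mu'$. We claim that, for suitable constants $T,\delta$, for all large $\ell$ and for $k=\lfloor\sqrt\ell\rfloor$,
\begin{equation}\label{eq:TV}
\|P_{kT}(\eta,\cdot)-P_{kT}(\eta^x,\cdot)\|_{\rm TV}\le C2^{-k}\qquad\text{for all $\eta$ and all }x\in C_0.
\end{equation}
We use a finite-size argument in the spirit of \cite{AH87}. Drive all chains by the same clocks and uniform variables. Let $M(x,y)$ be the supremum over $\eta$ of the probability that the chains started from $\eta$ and $\eta^x$ disagree at $y$ at time $T$. By \eqref{eq:odds} and Gr\"onwall's lemma, $M\le e^{T(Q_0+Q_1)}$ entrywise, where
\[
Q_0(y,v):=1_{|y-v|_\infty\le R},\qquad Q_1(y,v):=C\delta\sum_j|C_j|^{-1}1_{y,v\in C_j}.
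\]
Let $r(y)$ be the index of the cell containing $y$. Neither kernel changes $r$ by more than $R$, and the rows of $Q_1$ sum to $C\delta$. For a constant $C_1$ independent of $T$, $\delta$ and $\ell$, we therefore have
\begin{equation}\label{eq:speed}
\sum_yM(x,y)e^{r(y)-r(x)}\le e^{C_1T},\qquad \sum_{|y-x|_\infty>(C_1+1)T}M(x,y)\le e^{-T}+C\delta Te^{C_1T}.
\end{equation}
Next, compare our chain with the infinite volume heat-bath dynamics at $\lambda$, started from the same configuration. By \eqref{eq:odds} and Gr\"onwall's lemma, they disagree at $y$ at time $T$ with probability at most $e^{C_1T}(C\delta+e^{-(2\ell-|y|_\infty)})$. Since $\lambda$ is regular, it follows that
\[
M(x,y)\le Ce^{-m_0T}+2e^{C_1T}\big(C\delta+e^{-(2\ell-|y|_\infty)}\big).
\]
Sum this over $|y-x|_\infty\le(C_1+1)T$, and use \eqref{eq:speed} for the remaining $y$. Choosing first $T$ large and then $\delta$ small, we obtain $\sum_yM(x,y)\le\frac12$ whenever $r(x)\le\ell/2$ and $\ell$ is large.

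The oscillation of $P_Tg$ at $x$ is at most $\sum_yM(x,y)$ times the oscillation of $g$ at $y$. The left-hand side of \eqref{eq:TV} is therefore at most $\sum_yM^k(x,y)$. In this sum, the paths which stay in $\{r\le\ell/2\}$ contribute at most $2^{-k}$. By \eqref{eq:speed}, the others contribute at most $ke^{C_1Tk-\ell/2}$. This proves \eqref{eq:TV}.

\emph{Step 3: Removing low frequencies.} This step adapts Holley's passage from uniform ergodicity to a spectral gap \cite{Ho85}. Work on $\Omega$, conditionally on $\mathcal{K}$. Let $\cE$ be the Dirichlet form of $P_t$, which is comparable to $\sum_x\mu'((D'_x\,\cdot)^2)$. Write $\bar F=F_0+G$, where $F_0$ is the component of $\bar F$ in the eigenspaces whose decay rate is at most $1/(8T)$. Put $G=0$ off $\Omega$. Then $\mu'(G^2)\le8T\cE(\bar F)$, so $\|G\|^2=o(\ell^4)$ by \eqref{eq:small}.

We may write $F_0=P_{kT}g$, with $\cE(g)\le e^{k/4}\cE(\bar F)$. For $x\in C_0$, let $(\zeta,\zeta')$ be an optimal coupling of the two laws in \eqref{eq:TV}. By the Cauchy--Schwarz inequality,
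\[
|D'_xF_0(\eta)|^2\le C2^{-k}\,\E\big[(g(\zeta')-g(\zeta))^2\big].
\]
Decompose
\[
g(\zeta')-g(\zeta)=[g(\zeta')-g(\eta^x)]+D'_xg(\eta)+[g(\eta)-g(\zeta)].
\]
Along the stationary chain, an increment of $g$ over time $kT$ has mean square at most $2kT\cE(g)$. Moreover, the law of $\eta^x$ has a bounded density with respect to $\mu'$. Hence
\[
\mu'\big((D'_xF_0)^2\big)\le Ck\,2^{-k}e^{k/4}\,\cE(\bar F).
\]
An exchange in $C_0$ consists of two flips, so \eqref{eq:small} gives $\sup_{b\subset C_0}\|1_\Omega\nabla_bF_0\|\to0$. Together with \eqref{eq:barF}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
By Lemma \ref{lem:sub}, we may assume that Lemma \ref{lem:var} applies to $\xi$. Let $D_xF:=F(\eta^x)-F(\eta)$, and consider on local functions the closable quadratic forms
\[
\cE_r(F):=\sum_xa_x\|D_xF\|^2,\qquad a_x:=e^{|x|_\infty-r}.
\]
Their closures are associated with $e^{-r}\mathcal{N}$, for a single self-adjoint operator $\mathcal{N}\ge0$. Put $G^r:=(1+e^{-r}\mathcal{N})^{-1}G$. The sum $\sum_{r\in\Z}e^{-r}v(1+e^{-r}v)^{-2}$ is bounded uniformly in $v\ge0$. The spectral theorem thus gives $\sum_r\cE_r(G^r)\le C\|G\|^2$. Choose an integer $r\in[\ell/2,\ell]$ with $\cE_r(G^r)=o(\ell^3)$. By the Cauchy--Schwarz inequality,
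\begin{equation}\label{eq:layer}
\sum_x(a_x\wedge1)\|D_xG^r\|\le\Big(\sum_xa_x\wedge a_x^{-1}\Big)^{1/2}\cE_r(G^r)^{1/2}=o(\ell^2).
\end{equation}
In particular, the sum of $\|\nabla_bG^r\|$ over edges not contained in $\Lambda_r$ is $o(\ell^2)$.

Now let $\xi'$ be a form with local components, and take $b\subset\Lambda_r$. Put $\omega:=\nabla_bG^r-\xi'_b$. The operators $\nabla_b$ and $\nabla_b^*$ preserve the form domain, and commute with $D_x$ for $x$ far from $b$. Testing the resolvent equation with $\nabla_b^*\omega$ gives
\[
\langle\nabla_bG-\xi'_b,\omega\rangle-\|\omega\|^2=\sum_xa_x\langle D_xG^r,D_x\nabla_b^*\omega\rangle.
\]
If $x$ lies outside a neighbourhood $O_b$ of $b$, whose size depends only on $\xi'$ and $R$, then the summand equals $a_x\|\nabla_bD_xG^r\|^2\ge0$. Each remaining summand is at least $-Ca_x\|D_xG^r\|\|\omega\|$. Therefore
\[
\|\nabla_bG^r-\xi'_b\|\le\|\nabla_bG-\xi'_b\|+C\sum_{x\in O_b}a_x\|D_xG^r\|.
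\]
By \eqref{eq:layer}, the last terms sum to $o(\ell^2)$ over $b\subset\Lambda_r$. Lemma \ref{lem:var} now shows that
\[
\limsup_{\ell\to\infty}\Big\|\frac1{|\Lambda_r|}\sum_x\tau_{-x}\nabla_{x,x+e_j}G^r-\xi_j\Big\|\le2\|\xi_j-\xi'_j\|.
\]
The function $G^r$ is a limit of local functions in the form norm, which controls $\sum_b\|\nabla_b\,\cdot\|$. For local $F$ we have $\sum_x\tau_{-x}\nabla_{x,x+e_j}F=\nabla_{0,e_j}\Gamma_F$. The averages in the last display thus lie in the closure of the exact forms. Since $\xi'$ was arbitrary, so does $\xi$.
\end{proof}

\section{Equivalence of the Rate Functions}\label{sec:equiv}

\begin{theorem}\label{thm:equiv}
Assume (A1), and let $\lambda$ be regular. Then $\sigma^{\up}(\lambda)\ge\sigma(\lambda)=\sigma^{\lo}(\lambda)>0$.
\end{theorem}

\begin{proof}
We keep the notation of Section \ref{sec:closed}, and write
\[
\langle\vartheta,\xi\rangle:=\sum_j\mu(\vartheta_j\xi_j),\qquad\|\xi\|_c^2:=\sum_j\mu(c_j\xi_j^2),\qquad\|\vartheta\|_{1/c}^2:=\sum_j\mu(c_j^{-1}\vartheta_j^2).
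\]
The minimiser in \eqref{eq:sigma}, taken in the closure of the exact forms, depends linearly on $p$. Approximating it for $p=e_1$ and $p=e_2$ gives $\sigma^{\lo}=\sigma$.

\emph{Step 1: The flow $\theta$ detects the linear part.} Let $\bar\theta^i$ be associated with the family $(\theta^i_{0,b})_b$. For local $F$, \eqref{eq:iid} shows that $\mu((h_0-u)\tau_xF)$ decays exponentially in $|x|$, since only the event that $\tau_xF$ depends on the site $Y_0$ contributes. By \eqref{eq:div} and telescoping,
\[
\langle\bar\theta^i,\nabla\Gamma_F\rangle=\frac1L\sum_x\mu\big((h_{Le_i}-h_0)\tau_xF\big)=0.
\]
Similarly, $\mu((h_0-u)\eta_x)=u(1-u)\PP(Y_0=x)$. The form $\xi^p$ is the gradient of the formal sum $\sum_x(p\cdot x)\eta_x$, so
\[
\langle\bar\theta^i,\xi^p\rangle=\frac{u(1-u)}L\sum_x(p\cdot x)\big[\PP(Y_0=x-Le_i)-\PP(Y_0=x)\big]=u(1-u)p_i.
\]
As $\bar\theta^i$ is bounded, these identities show that $\sigma>0$. By Theorem \ref{thm:closed}, any closed $\xi$ is $\xi^p$ plus a limit of exact forms, and then $\|\xi\|_c^2\ge2\sigma|p|^2$ by \eqref{eq:sigma}. For every unit vector $q$ and every closed $\xi$, it follows that
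\begin{equation}\label{eq:thomson}
\Big\langle\sum_iq_i\bar\theta^i,\xi\Big\rangle\le\frac{u(1-u)}{\sqrt{2\sigma}}\,\|\xi\|_c .
\end{equation}

\emph{Step 2: Duality.} Fix a box. Given the spins outside it, the map $F\mapsto(\nabla_bF)_b$, over the edges of the box, acts between finite-dimensional spaces. Their inner products depend on only finitely many outside spins. The range of this map in $L^2(\mu)$ is therefore closed, and the cycles supported on these edges are dense in its orthogonal complement. Moreover, $\langle\bar\psi,\xi\rangle=\sum_b\mu(\psi_b\xi_b)$ for every cycle $\psi$.

The closed forms are thus exactly the annihilator of $\mathcal{Z}:=\{\bar\psi:\psi\text{ a cycle}\}$. By \eqref{eq:thomson}, the distance from $\sum_iq_i\bar\theta^i$ to $\mathcal{Z}$ in the norm $\|\cdot\|_{1/c}$ is at most $u(1-u)/\sqrt{2\sigma}$. Approximate the orthogonal projections of $\bar\theta^1$ and $\bar\theta^2$ onto the closure of $\mathcal{Z}$ by cycles, and subtract these cycles. For every $\epsilon>0$, this produces an admissible pair $\vartheta$ with
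\[
\sup_{|q|=1}\mu(W_q^\vartheta)\le\frac{u^2(1-u)^2}{\sigma}+\epsilon.
\]
By \eqref{eq:two}, $\sigma^{\up}\ge\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:empty}]
By (A2) and Theorem \ref{thm:equiv}, we have $|\Psi^{\up}|\ge|\Psi|=|\Psi^{\lo}|$ on $[-\infty,\infty]$. Theorem \ref{thm:empty} now follows from Theorem \ref{thm:partial}. Under (A3), the closed convex set $\cC_0$ contains every Gibbs measure, so $\cC_0=\cC$. Then $\cI^{\up}\ge\cI=\cI^{\lo}$, and Theorem \ref{thm:partial} gives Theorem \ref{thm:main}.
\end{proof}

\end{document}
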